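\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\rr}{\tilde r}

\begin{document}
\title{Prescribed Type-I Singularities for Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every asymptotically conical Lagrangian self-shrinker is the tangent flow of a compact Lagrangian mean curvature flow at an isolated Type-I singularity, in any K\"ahler--Einstein manifold. No symmetry, stability or topological hypothesis is needed. The flow can be continued past the singularity along any Lagrangian self-expander with the same cone. As a corollary, Schoen--Wolfson cones of every type form from smooth closed Lagrangian surfaces in every K\"ahler--Einstein surface.
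\end{abstract}

\section{Introduction}

\subsection{Background on Lagrangian mean curvature flow}
Let $(X,g,J,\omega)$ be a K\"ahler manifold of complex dimension $n\ge2$, with $\omega=g(J\cdot,\cdot)$ and $\operatorname{Ric}=\kappa g$. Smoczyk \cite{Smo} showed that the mean curvature flow $\partial_tf=H$ preserves the class of closed Lagrangian immersions in $X$. Its singularities are modeled on Lagrangian \emph{shrinkers}, the solutions of $H=-x^\perp/2$ in $\C^n$. A singularity at time $0$ is of \emph{Type I} if $|A|^2\le C/|t|$.

When the Maslov class vanishes there are no Type-I singularities, by work of Wang \cite{Wan} and Neves \cite{Nev}. Without this hypothesis there are many candidates. Schoen and Wolfson \cite{SW} found Lagrangian cones $C_{p,q}\subset\C^2$ that describe the singularities of area minimizers among Lagrangian surfaces. Lee and Wang \cite{LW1} constructed shrinkers and expanders asymptotic to these cones, and joined them into eternal Brakke flows. Large families of such solutions in all dimensions are given in \cite{LW2} and by Joyce, Lee and Tsui \cite{JLT}.

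These models are noncompact, so their existence does not show that a compact flow ever meets them. Konno \cite{Kon} obtained Lee--Wang shrinkers as blowups of explicit circle-invariant flows in ALE spaces. His construction requires a symmetry of both the model and the ambient space. As far as we know, it has been open whether a general asymptotically conical Lagrangian shrinker occurs in a compact Lagrangian flow, even in $\C^n$.

\subsection{Realization of singularity models and main theorem}
The corresponding question has been answered for other flows. Stolarski \cite{Sto} realized every asymptotically conical Ricci shrinker by a closed Ricci flow. Lee and Zhao \cite{LZ} did the same for embedded hypersurfaces. Chen, Lee, Sun and Zhao \cite{CLSZ} extended the result for hypersurfaces to Riemannian ambient spaces, and prescribed first-order asymptotics with decay rates in $(0,1/2)$. In the Lagrangian setting, Stolarski and Su \cite{SS} constructed Type-II singularities whose tangent flows are special Lagrangian cones.

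Our main result settles the question for Lagrangian shrinkers with conical ends. The definitions are in Section \ref{sec:def}.

\begin{theorem}\label{thm:A}
Let $\Sigma$ be a nonflat asymptotically conical Lagrangian shrinker in $\C^n$. Let $x_0$ be a point of a K\"ahler--Einstein manifold $X$, and fix a unitary identification $T_{x_0}X\cong\C^n$. There is a smooth Lagrangian mean curvature flow of a closed manifold in $X$, defined for $t\in[-T,0)$, whose only singular point at time $0$ is $x_0$. The singularity is of Type I, and its unique tangent flow is $\sqrt{-t}\,\Sigma$. If $\Sigma$ and the link of its cone are embedded, the flow can be taken to be embedded.
\end{theorem}

The shrinker may be immersed or nonorientable, and it may have several ends or none. Taking a product with a large torus also realizes $\Sigma\times\R^k$ in $\C^{n+k}$.

Theorem \ref{thm:A} is a consequence of Theorem \ref{thm:main}. That theorem prescribes finitely many singularities at once, approximately prescribes the whole singular time slice, and continues the flow along given expanders. It applies to the examples above as follows.

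\begin{corollary}\label{cor:SW}
Let $p>q\ge1$ be coprime.
\begin{enumerate}
\item[(a)] Every K\"ahler--Einstein surface contains a smooth closed immersed Lagrangian surface whose flow converges in finite time to a surface with one conical point. The cone is $C_{p,q}$ if $p$ is even, and a union of two unitary copies of $C_{p,q}$ if $p$ is odd. For $(p,q)=(2,1)$ the flow is embedded.
\item[(b)] Consider the eternal solution of \cite{LW1} with $p,q$ odd, or any of the periodic eternal solutions of \cite[\S3.3]{JLT}. In every K\"ahler--Einstein manifold of the same dimension, it is the blowup, for negative and positive times, of a compact Lagrangian flow that is smooth except at one point of spacetime.
\end{enumerate}
\end{corollary}

In Euclidean space we can also choose the leading deviation from the shrinker, with no upper bound on its decay rate. Let $\cL=\Delta-\frac12\langle y,\nabla\,\cdot\,\rangle$ be the drift Laplacian of $\Sigma$.

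\begin{theorem}\label{thm:B}
Let $X=\C^n$ and $x_0=0$. Let $\varphi$ be an eigenfunction of $-\cL$ in the Gaussian $L^2$-space, with eigenvalue $\lambda>1$. The flow in Theorem \ref{thm:A} can be chosen so that its rescaling by $(-t)^{-1/2}$ is, on compact subsets of $\Sigma$, the normal graph of
\[
-e^{-(\lambda-1)\tau}J\nabla\varphi+o(e^{-(\lambda-1)\tau}),\qquad \tau=-\log(-t)\to\infty .
\]
\end{theorem}

\subsection{Remarks on the proof}
The constructions of \cite{Sto,LZ,CLSZ} add truncated unstable eigenfunctions to the initial data and choose their coefficients by a topological argument. This does not carry over directly to Lagrangians. A Lagrangian deformation is a closed $1$-form, and a closed form on the core of $\Sigma$ need not extend to the compact manifold. Yet the non-exact directions are unstable: an error in a period of the Liouville form grows like $e^\tau$ under rescaling.

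We remove these directions before doing any analysis. The periods obey a linear ODE, which is solved by running the self-similar flow in a Darboux chart with the clock $s=(e^{\kappa t}-1)/\kappa$. We glue this flow to an outer flow so that the failure to move by mean curvature is a \emph{globally exact} $1$-form. Exactness must also hold on loops that enter the core through one end and leave through another.

What remains is a scalar equation whose linearization is the heat equation. For $t<0$ we need solutions that vanish to order greater than two at the singular point. On the shrinker we find them by integrating the high modes forward in time and the low modes backward from $\tau=\infty$. A barrier then converts Gaussian $L^2$-bounds into pointwise bounds. This technique is used for ancient flows by Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}, and forward in time for the Yang--Mills flow by Kim and Lee \cite{KL}. Lemma \ref{lem:eig} and Proposition \ref{prop:model} are scalar versions of their estimates. We transplant the resulting inverse to the compact flow and apply the contraction principle. The closed Lagrangian needed in Theorem \ref{thm:A} comes from the Gromov--Lees theorem and Lagrangian surgery.

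Positive times are easier, and earlier results exist. Begley and Moore \cite{BM} flowed out of transverse double points along expanders. Ghosh \cite{Gho} treated unions of special Lagrangian cones in Calabi--Yau manifolds. As in \cite{Gho}, our outer flow is a first-order perturbation of the singular Lagrangian.

\subsection{Outline of the paper}
Section \ref{sec:prelim} reduces the flow to a scalar equation and records the spectral properties of $\cL$. Section \ref{sec:est} builds the approximate flow and proves the linear and nonlinear estimates. The results stated above are proved in Section \ref{sec:main}. The appendix states the standard theorems that we quote.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cones, solitons and conifolds}\label{sec:def}
On $\C^n$ we use the standard structures $g_0,\omega_0$ and the primitive $\nu_0=\frac12\omega_0(x,\cdot)$. Let $\iota:\Gamma\to S^{2n-1}$ be a Legendrian immersion of a closed $(n-1)$-manifold, which may be disconnected or empty. The \emph{Lagrangian cone} $C$ with link $\iota$ is the immersion $c(r,\sigma)=r\iota(\sigma)$ of $(0,\infty)\times\Gamma$. It satisfies $c^*\nu_0=0$.

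\begin{definition}
A Lagrangian \emph{shrinker} $F_-$, or \emph{expander} $F_+$, is a proper Lagrangian immersion $F_\pm:\Sigma_\pm\to\C^n$ with $H=\pm F_\pm^\perp/2$. It is \emph{asymptotic to $C$} if the complement of a compact subset of $\Sigma_\pm$ is parametrized as $c+w_\pm$ on $(R_0,\infty)\times\Gamma$, where $w_\pm$ is normal to $C$ and
\begin{equation}\label{eq:AC}
|\nabla^kw_\pm|\le C_kr^{-1-k}\qquad(k\ge0).
\end{equation}
\end{definition}

Given such solitons, put $S_s=\sqrt{|s|}\,F_\pm$ for $\pm s>0$, and $S_0=c$. If no expander is given, all statements below are to be read for nonpositive times only.

The family $S_s$ is smooth across $s=0$ away from the origin. Indeed, over a compact part of the cone it is the normal graph of $w_s=\sqrt{|s|}\,w_\pm(r/\sqrt{|s|},\sigma)$. By \eqref{eq:AC}, this tends to zero with all spatial derivatives. The graphical mean curvature flow equation expresses each $\partial_s^jw_s$ as a fixed smooth function of the spatial jet of $w_s$. Hence the one-sided limits of all derivatives exist and agree. Conversely, smoothness up to $s=0$ gives $|\nabla^kw_s|\le C_k|s|$ at $r=1$, which is \eqref{eq:AC} after scaling.

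We denote by $\cS$ the $(n+1)$-manifold formed by the domains of all the $S_s$. Parabolic dilations act on $\cS$, and the subset $\{|x|^2+|s|=1\}$ is compact.

\begin{definition}
A \emph{Lagrangian conifold} in $X$ is a continuous map $f_0:L\to X$ from a compact metric space, together with points $p_1,\dots,p_m\in L$, such that:
\begin{enumerate}
\item[(i)] $L'=L\setminus\{p_1,\dots,p_m\}$ is a manifold on which $f_0$ is a Lagrangian immersion;
\item[(ii)] $p_i$ is the only preimage of $x_i=f_0(p_i)$;
\item[(iii)] a punctured neighborhood of $p_i$ is identified with $(0,r_0)\times\Gamma_i$, and there $f_0=\Upsilon_i\circ c_i$ for a Lagrangian cone $C_i$. Here $\Upsilon_i:B_{r_0}\to X$ is a chart centered at $x_i$, with $\Upsilon_i^*\omega=\omega_0$, and with $\Upsilon_i^*g=g_0$ at the origin.
\end{enumerate}
\end{definition}

\subsection{Reduction to a scalar equation}
For a Lagrangian immersion $f:M\to X$, let $\alpha_f=\omega(H,df\,\cdot)$ be the mean curvature form. If $\nu$ is a primitive of $\omega$ on a ball, the canonical bundle has a unit section $\Omega$ on that ball with $\nabla\Omega=i\kappa\nu\otimes\Omega$. Let $\theta\in\R/\pi\mathbb Z$ be the argument of $\Omega$ on a Lagrangian plane. Differentiating $\Omega(e_1,\dots,e_n)$ for an orthonormal frame of $M$ gives the standard formula
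\begin{equation}\label{eq:angle}
\alpha_f=-d\theta+\kappa f^*\nu .
\end{equation}
In particular, $\alpha_f$ is closed.

The \emph{defect} of a family of Lagrangian immersions $f_t$ is the $1$-form
\[
\omega(\partial_tf_t,df_t\,\cdot)-\alpha_{f_t}.
\]
Tangential velocities do not contribute to it. It vanishes exactly when the normal velocity is $H$.

A Lagrangian immersion $f$ extends to a map $\Phi_f$ from a neighborhood of the zero section of $T^*M$ to $X$ with
\[
\Phi_f^*\omega=\sum_i d\xi_i\wedge dx^i,\qquad \partial_a|_{a=0}\Phi_f(x,a\xi)=-J\,df(\xi^\sharp).
\]
We always use the map obtained from the normal exponential map by Moser's argument, with the primitive given by radial integration in the fibers. This construction involves no choices. It is local, smooth in parameters, and commutes with reparametrization and rescaling. Thus, if $f$ and $X$ have bounded geometry to all orders at scale $\ell$ near a point, then near that point $\Phi_f$ is defined for $|\xi|<\varepsilon_0\ell$ and has uniformly bounded derivatives at that scale. For closed $1$-forms $\beta_t$, the maps $\hat f_t=\Phi_f\circ\beta_t$ are Lagrangian, and $\omega(\partial_t\hat f_t,d\hat f_t\,\cdot)=\partial_t\beta_t$.

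\begin{lemma}\label{lem:graph}
For a closed $1$-form $\beta$ that is small in $C^1$,
\[
\alpha_{\Phi_f\circ\beta}=\alpha_f+\kappa\beta+d\,\cH_f(\beta).
\]
Here $\cH_f(\beta)(x)$ is a smooth real function of $x$, $\beta(x)$ and $\nabla\beta(x)$. It vanishes at $\beta=0$, and its linearization there is $\operatorname{div}\beta$.
\end{lemma}
\begin{proof}
Let $f^a=\Phi_f\circ(a\beta)$ for $a\in[0,1]$, and let $\theta^a$ be the angle of $f^a$. Locally define
\[
\cH_f(\beta)=\int_0^1\big(-\partial_a\theta^a+\kappa\,\nu(\partial_af^a)\big)\,da .
\]
Replacing $\nu$ by $\nu+dh$ adds $\kappa h$ and a constant to $\theta$. The integrand is unchanged, so $\cH_f$ is globally defined. Cartan's formula gives $\partial_a(f^a)^*\nu=\beta+d(\nu(\partial_af^a))$, and the identity follows from \eqref{eq:angle}.

To linearize at $x$, choose $\nu$ to vanish at $f(x)$. Then $\nabla\Omega=0$ there. With $Y=-J\,df(\beta^\sharp)$ we obtain
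\[
\partial_a\theta^a|_{a=0}=\sum_i\langle\nabla_{e_i}Y,Je_i\rangle=-\operatorname{div}\beta .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $f_t$ be a Lagrangian family with normal velocity and exact defect $dE$. The family $f^u_t=\Phi_{f_t}\circ du$ has zero defect if
\begin{equation}\label{eq:PDE}
(\partial_t-\Delta-\kappa)u=-E+Q(u).
\end{equation}
Here $\Delta$ is the Laplacian of $f_t^*g$. The term $Q(u)$ is a smooth function of $(x,t,du,\nabla du)$ that vanishes to second order at $(du,\nabla du)=0$.
\end{lemma}
\begin{proof}
Write $\Phi_t=\Phi_{f_t}$. Since $\Phi_t^*\omega$ does not depend on $t$, the form $\omega(\partial_t\Phi_t,d\Phi_t\,\cdot)$ is closed. It therefore equals the pullback of $\omega(\partial_tf_t,df_t\,\cdot)$ to $T^*M$ plus $dK_t$, where $K_t$ vanishes on the zero section. The part of $K_t$ linear in $\xi$ is $\omega(\partial_tf_t,-J\,df_t(\xi^\sharp))$. This is zero because the velocity is normal. By Lemma \ref{lem:graph}, the defect of $f_t^u$ is
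\[
d\big(E+K_t(du)+\partial_tu-\kappa u-\cH_{f_t}(du)\big).
\]
Set $Q(u)=\cH_{f_t}(du)-\Delta u-K_t(du)$.
\end{proof}

\subsection{Spectral properties of the drift Laplacian}
Let $y$ be the position vector of $\Sigma_-$. All integrals and Sobolev spaces on $\Sigma_-$ carry the weight $e^{-|y|^2/4}$. The shrinker equation gives $\cL|y|^2=2n-|y|^2$. Multiplying by $\phi^2$ and integrating by parts yields the inequality of Ecker \cite{Eck},
\begin{equation}\label{eq:Ecker}
\int|y|^2\phi^2\le4n\int\phi^2+16\int|\nabla\phi|^2,\qquad\phi\in H^1 .
\end{equation}
Hence $H^1$ embeds compactly in $L^2$, and $-\cL$ has discrete nonnegative spectrum.

Since $|\nabla|y|^2|\le2|y|$, we have $\cL|y|^{2a}=-a|y|^{2a}+O(|y|^{2a-2})$ for each real $a$. Given $a\ge0$, choose first $B$ and then $R_1$ large. The function $b_a=|y|^{2a}-B|y|^{2a-2}$ then satisfies
\begin{equation}\label{eq:barrier}
(-\cL-a)b_a\ge|y|^{2a-2},\qquad \tfrac12|y|^{2a}\le b_a\le|y|^{2a}\qquad\text{on }\{|y|\ge R_1\}.
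\end{equation}

\begin{lemma}\label{lem:eig}
If $\varphi$ is an eigenfunction of $-\cL$ with eigenvalue $\lambda$, then $|\varphi|\le C(1+|y|^2)^\lambda$.
\end{lemma}
\begin{proof}
Enlarge $R_1$ so that $R_1^2>4n+16\lambda$. Choose $C$ with $|\varphi|<Cb_\lambda$ on $\{|y|=R_1\}$. Let $\phi=(\pm\varphi-Cb_\lambda)_+$ on $\{|y|\ge R_1\}$, and let $\phi=0$ elsewhere. Then $\phi\in H^1$, and testing \eqref{eq:barrier} against $\phi$ gives $\int|\nabla\phi|^2\le\lambda\int\phi^2$. By \eqref{eq:Ecker},
\[
R_1^2\int\phi^2\le(4n+16\lambda)\int\phi^2 .
\]
Thus $\phi=0$.
\end{proof}

\section{Estimates for the scalar equation}\label{sec:est}
Fix a conifold $f_0:L\to X$ and solitons asymptotic to its cones. Each construction near a singular point is performed at every $p_i$ separately, so we drop the index $i$. After scaling $g$, we may assume that $r_0=2$. Let $\zeta$ be smooth and nondecreasing, with $\zeta(a)=a$ for $a\le\frac12$ and $\zeta(a)=1$ for $a\ge1$. From now on, $r$ denotes $\zeta$ of the cone radius on the conical parts of $L'$, and $r=1$ on the rest of $L'$.

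Fix $\delta\in(0,1)$ such that
\begin{equation}\label{eq:mu}
\mu=1+\delta/2\quad\text{is not an eigenvalue of $-\cL$ on any of the shrinkers.}
\end{equation}
In the \emph{Euclidean case}, meaning that $X=\C^n$ and $\Upsilon$ is the identity, we allow any $\delta>0$ satisfying \eqref{eq:mu}. The only small parameter is $T$. We define $R$ by
\[
\sqrt T=R^{2+\delta}.
\]
Constants in this section do not depend on $T$. We also fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The approximate flow}
Let $s(t)=(e^{\kappa t}-1)/\kappa$, with $s(t)=t$ if $\kappa=0$. Then $s'=1+\kappa s$. The \emph{inner flow} is $\Upsilon\circ S_{s(t)}$.

In the chart $\Upsilon$, take $\nu=\nu_0$ and normalize $\Omega$ to equal $dz^1\wedge\dots\wedge dz^n$ at the origin. Let $\theta^e$ be the Euclidean Lagrangian angle. The difference $\theta-\theta^e$ is a function on the product of $B_2$ with the Lagrangian Grassmannian, and it vanishes over the origin. It therefore lifts to a smooth real function with the same property. Let $E^{\rm in}$ be this lift, evaluated on the tangent planes of the inner flow. In the Euclidean case $E^{\rm in}=0$.

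\begin{lemma}\label{lem:inner}
The defect of the inner flow is $dE^{\rm in}$.
\end{lemma}
\begin{proof}
The Euclidean mean curvature of $S_s$ is $H^e=x^\perp/(2s)$, and $\omega_0(H^e,\cdot)=-d\theta^e$ on $S_s$. Hence $S_s^*\nu_0=-s\,d\theta^e$. By \eqref{eq:angle}, the mean curvature form with respect to $g$ is $-d\theta-\kappa s\,d\theta^e$. Since $\Upsilon$ is symplectic, the velocity contributes $-s'\,d\theta^e=-(1+\kappa s)\,d\theta^e$. The difference is $d\theta-d\theta^e$.
\end{proof}

On subsets of $L'\times[-T,T]$, we write $h=\mathcal O(r^a)$ if $|\partial_t^j\nabla^kh|\le C_{jk}r^{a-2j-k}$ for all $j,k$. Put $\alpha_0=\alpha_{f_0}=\mathcal O(r^{-1})$ and $\cH=\cH_{f_0}$.

Since $T/R^2\to0$, over the annulus $\{R/2\le r\le4R\}$ the inner flow can be written as $\Phi_{f_0}\circ\eta_t$. Here $\eta_t$ is closed, $\eta=\mathcal O(r)$, and $\eta_0=0$. Lemmas \ref{lem:graph} and \ref{lem:inner} give
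\[
(\partial_t-\kappa)\eta=\alpha_0+d\big(\cH(\eta)+E^{\rm in}\big).
\]
Integrating this ODE from $t=0$, we find
\[
\eta_t=s(t)\alpha_0+d\psi_t,\qquad
\psi_t=\int_0^te^{\kappa(t-t')}\big(\cH(\eta_{t'})+E^{\rm in}_{t'}\big)\,dt'=\mathcal O(r^2).
\]
With $\chi_R=\chi(r/R)$, define closed forms on $\{r\ge R/2\}$ by
\[
\beta_t=s(t)\alpha_0+d(\chi_R\psi_t).
\]
Then $\beta=\mathcal O(r)$ and $\beta_0=0$, so $r^{-1}|\beta|+|\nabla\beta|\le CT/r^2$. Moreover $\beta=\eta$ where $r\le R$.

The \emph{approximate flow} $f_t$ is $\Phi_{f_0}\circ\beta_t$ over $\{r\ge R/2\}$, and it is the inner flow inside. By Lemma \ref{lem:graph}, its defect on the outer part is the differential of
\begin{equation}\label{eq:E}
E=(\partial_t-\kappa)(\chi_R\psi)-\cH(\beta)=\chi_RE^{\rm in}+\chi_R\cH(\eta)-\cH(\beta).
\end{equation}
On every component of the overlap $\{R/2\le r\le R\}$, this function equals $E^{\rm in}$, with no additive constant. We extend it by $E^{\rm in}$. The defect of $f_t$ is then $dE$ everywhere.

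Let $\cM$ be the spacetime of this family for $|t|\le T$. It is a smooth manifold whose slice at $t=0$ is $L'$. Its slices for $\pm t>0$ are copies of the closed manifold $M_\pm$ obtained from $L$ by replacing the tip of each cone with the core of $\Sigma_\pm$. We write $\cM_-=\cM\cap\{t\le0\}$. From now on, $\partial_t$ is the time derivative along normal trajectories, and
\[
\cD=\partial_t-\Delta .
\]

\subsection{Function spaces}
Let $\rr=\zeta(|\Upsilon^{-1}\circ f_t|)$ on the inner part of $\cM$ and on the part over cone radii less than $3/2$. Let $\rr=1$ elsewhere. Put
\[
\rho=(\rr^2+|t|)^{1/2}.
\]

The approximate flow has bounded geometry at scale $\rho$, uniformly in $T$. This means that there is a small $\varepsilon_1>0$ with the following property. After parabolic rescaling about $z\in\cM$ by $(\varepsilon_1\rho(z))^{-1}$, a neighborhood of $z$ is a graph over $B_2\times[-4,4]$, with uniform bounds on all derivatives. The time interval is truncated where it meets the initial or final time. On the inner part, this follows from the compactness of $\{|x|^2+|s|=1\}\subset\cS$. On the outer part, it follows from the bounds on $\beta$. In particular,
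\begin{equation}\label{eq:r2}
|\cD\rr^2|\le C,\qquad|\nabla\rr^2|\le C\rr .
\end{equation}

Let $P(z)$ be the part of this neighborhood over $B_1\times[-1,1]$. Let $|u|_{0;z}$ be the parabolic H\"older norm of exponent $\frac12$ on $P(z)$, in the rescaled coordinates. Let $|u|_{2;z}$ be the sum of these norms for $u$, its first and second spatial derivatives, and its time derivative. Set
\[
\|u\|_{k,a}=\sup_z\rho(z)^{-a}|u|_{k;z}\qquad(k=0,2),
\]
and denote the corresponding Banach spaces by $C^k_a$.

We use the same notation on $\cM_-$. We also use it on $\cS_\sigma=\cS\cap\{-\sigma\le s\le0\}$, where $\rho=(|x|^2+|s|)^{1/2}$. A function on negative times with finite norm extends to the slice at time zero.

Applying Theorem \ref{thm:Schauder} near each point gives, on any of these spacetimes,
\begin{equation}\label{eq:Schauder}
\|u\|_{2,2+\delta}\le C\big(\sup\rho^{-2-\delta}|u|+\|\cD u\|_{0,\delta}+\|u\|_{\rm init}\big).
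\end{equation}
Here $\|u\|_{\rm init}$ is the scale-invariant $C^{2,1/2}$-norm of the initial value, with weight $\rho^{-2-\delta}$. On $\cS_\sigma$, the operator $\cD$ is replaced by its Euclidean counterpart $\cD_0=\partial_s-\Delta_{S_s}$.

\begin{lemma}\label{lem:error}
We have $\|E\|_{0,\delta}\to0$ as $T\to0$.
\end{lemma}
\begin{proof}
Since $\theta-\theta^e$ is smooth and vanishes over the origin, $|E^{\rm in}|_{0;z}\le C\rho(z)$. This term occurs only where $\rho\le CR$. It contributes at most $CR^{1-\delta}$ in general, and nothing in the Euclidean case.

The remaining term $h=\chi_R\cH(\eta)-\cH(\beta)$ in \eqref{eq:E} is supported in $\{r\ge R\}$. It is $\mathcal O(1)$ and vanishes at $t=0$. Thus $|h|+r|\nabla h|\le CT/r^2$, and its rescaled H\"older seminorm in time is at most $C(T/r^2)^{3/4}$. Hence $|h|_{0;z}\le C\sqrt T/r$, and
\[
\|h\|_{0,\delta}\le C\sqrt T\,R^{-1-\delta}=CR .\qedhere
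\]
\end{proof}

\subsection{Linear estimates on the shrinker}
In the variables $y=x/\sqrt{-s}$ and $\tau=-\log(-s)$, we have
\[
\cD_0=e^\tau(\partial_\tau-\cL),\qquad\rho^2=e^{-\tau}(1+|y|^2).
\]
If $\varphi$ is an eigenfunction with eigenvalue $\lambda$, then $\hat\varphi=e^{-\lambda\tau}\varphi$ solves $\cD_0\hat\varphi=0$ for all $s<0$. Lemma \ref{lem:eig} says that $|\hat\varphi|\le C\rho^{2\lambda}$. Interior Schauder estimates then give
\begin{equation}\label{eq:eig}
\|\hat\varphi\|_{2,2\lambda}\le C\qquad\text{on }\cS\cap\{s\le0\}.
\end{equation}

\begin{proposition}\label{prop:model}
The operator $\cD_0:C^2_{2+\delta}(\cS_\sigma)\to C^0_\delta(\cS_\sigma)$ has a linear right inverse $G$, bounded independently of $\sigma>0$.
\end{proposition}
\begin{proof}
By scaling, we may take $\sigma=1$, so that $\tau\ge0$. Let $\|h\|_{0,\delta}\le1$. We must solve
\[
(\partial_\tau-\cL)u=\hat h,\qquad\text{where }\hat h=e^{-\tau}h\text{ and }|\hat h|\le e^{-\mu\tau}(1+|y|^2)^{\mu-1}.
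\]
Let $\Pi_>$ and $\Pi_<$ be the projections onto the eigenspaces of $-\cL$ with eigenvalues above and below $\mu$. Define
\[
u(\tau)=\int_0^\tau e^{(\tau-\tau')\cL}\Pi_>\hat h(\tau')\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\cL}\Pi_<\hat h(\tau')\,d\tau' .
\]
The second integral takes values in a finite-dimensional space. We have $\|\hat h(\tau)\|_{L^2}\le Ce^{-\mu\tau}$, and $\mu$ has positive distance from the spectrum. Hence
\[
\|u(\tau)\|_{L^2}\le Ce^{-\mu\tau}.
\]
The function $u$ is the usual weak solution in $L^2_{\rm loc}([0,\infty);H^1)$ with initial value $u(0)$. This initial value is a combination, with bounded coefficients, of eigenfunctions with eigenvalues below $\mu$. By \eqref{eq:eig}, $\|u\|_{\rm init}\le C$.

Take $R_1$ as in \eqref{eq:barrier} with $a=\mu$. Local parabolic estimates show that $u$ is a classical solution and that $|u|\le Ce^{-\mu\tau}$ on $\{|y|\le R_1\}$. On the complement, \eqref{eq:barrier} gives
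\[
(\partial_\tau-\cL)(e^{-\mu\tau}b_\mu)\ge e^{-\mu\tau}|y|^{2\mu-2}.
\]
For large $C_1$, the function $\pm u-C_1e^{-\mu\tau}b_\mu$ is therefore a subsolution on $\{|y|\ge R_1\}$. It is negative when $|y|=R_1$ and when $\tau=0$. Let $\phi$ be its positive part, extended by zero. Testing against $\phi$ gives
\[
\frac{d}{d\tau}\int\phi^2\le-2\int|\nabla\phi|^2\le0 ,
\]
so $\phi=0$. Thus $|u|\le Ce^{-\mu\tau}(1+|y|^2)^\mu=C\rho^{2+\delta}$. Set $Gh=u$ and apply \eqref{eq:Schauder}.
\end{proof}

\subsection{Linear estimates on the approximate flow}

\begin{proposition}\label{prop:inverse}
For small $T$, the operator $\cD-\kappa:C^2_{2+\delta}(\cM)\to C^0_\delta(\cM)$ has a linear right inverse $\cG$, bounded independently of $T$.
\end{proposition}
\begin{proof}
We have $\cD-\kappa=e^{\kappa t}\cD e^{-\kappa t}$, and multiplication by $e^{\pm\kappa t}$ is uniformly bounded on our spaces. So it suffices to treat $\cD$. Let $\|h\|_{0,\delta}\le1$.

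\emph{Step 1: the inner region, $t\le0$.} Identify $\cM_-\cap\{\rr\le3R/4\}$ with a subset of $\cS_{|s(-T)|}$ by means of $\Upsilon$ and $s(t)$. The two families of norms are uniformly equivalent there. Since $\Upsilon^*g=g_0+O(|x|)$ and $s'=1+O(|t|)$, the rescaled coefficients of $\cD$ and $\cD_0$ differ by $O(\rho)$, together with their derivatives. Hence
\begin{equation}\label{eq:compare}
\|(\cD-\cD_0)v\|_{0,\delta}\le CR\,\|v\|_{2,2+\delta}\qquad\text{if }\operatorname{supp}v\subset\{\rr\le R/2\}.
\end{equation}
Let $\chi_1=\chi(4\rr/R)$ and $v=\chi_1G(\chi_1h)$. Then $\|v\|_{2,2+\delta}\le C$ and $\cD_0v=h-h'$, where
\[
h'=(1-\chi_1^2)h-[\cD_0,\chi_1]G(\chi_1h).
\]
The function $h'$ is supported in $\{\rr\ge R/4\}$, and $\|h'\|_{0,\delta}\le C$.

\emph{Step 2: the outer region, $t\le0$.} On the closed manifold $M_-$, solve $\cD w=h'$ for $t\in[-T,0)$ with $w(-T)=0$. By \eqref{eq:r2}, for small $T$,
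\[
\cD\big[2(t+T)(\rr^2+R^2)^{\delta/2}\big]\ge2\Big(1-\frac{CT}{R^2}\Big)(\rr^2+R^2)^{\delta/2}\ge\rho^\delta .
\]
The maximum principle gives
\[
|w|\le CT\rho^\delta\le C\,\frac T{R^2}\,\rho^{2+\delta}\qquad\text{on }\{\rr\ge R/32\}.
\]
By Theorem \ref{thm:Schauder}, $|w|_{2;z}\le C\rho^{2+\delta}$ where $\rr\ge R/20$. Where $R/20\le\rr\le R/6$, the source $h'$ vanishes nearby, so the same theorem gives the better bound $|w|_{2;z}\le C(T/R^2)\rho^{2+\delta}$.

Let $\chi_2=1-\chi(16\rr/R)$. Then $\chi_2h'=h'$ and $\|\chi_2w\|_{2,2+\delta}\le C$. Moreover,
\[
\cD(v+\chi_2w)-h=(\cD-\cD_0)v+[\cD,\chi_2]w .
\]
By \eqref{eq:compare} and the better bound on $w$, the right side has norm at most $C(R+T/R^2)$. This is less than $\frac12$ for small $T$. The map $h\mapsto v+\chi_2w$ is linear, so a Neumann series gives a uniformly bounded right inverse on $\cM_-$.

\emph{Step 3: positive times.} Let $u$ be the solution just found on $\cM_-$. By \eqref{eq:r2}, for a large constant $B$ the function $b=(\rr^2+Bt)^\mu$ satisfies $\cD b\ge\rho^\delta$ for $t>0$. It is comparable to $\rho^{2+\delta}$.

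For small $t_0>0$, transport $u(\cdot,0)$ along $\partial_t$ to the part of the slice $\{t=t_0\}$ where $\rr\ge t_0^{1/4}$, and multiply it by $1-\chi(\rr/t_0^{1/4})$. The result is a function on $M_+$ bounded by $Cb$. Solve $\cD u_{t_0}=h$ on $M_+\times[t_0,T]$ with this initial value. The maximum principle gives $|u_{t_0}|\le Cb$, uniformly in $t_0$.

Theorem \ref{thm:Schauder} gives uniform bounds on compact subsets of $\cM$, up to the initial time. A subsequence therefore converges as $t_0\to0$. The limit solves $\cD u=h$ for $t>0$, and it attains $u(\cdot,0)$ on $L'$ together with two spatial derivatives. By the equation, the time derivatives also match at $t=0$. We obtain a solution on $\cM$ with $|u|\le C\rho^{2+\delta}$, and \eqref{eq:Schauder} bounds its norm.

The difference of two such extensions tends to zero uniformly as $t\downarrow0$. It therefore vanishes by the maximum principle. Hence the extension is unique and depends linearly on $h$.
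\end{proof}

\subsection{Nonlinear estimates}

\begin{lemma}\label{lem:Q}
There is $\varepsilon_2>0$ such that, if $\|u\|_{2,2},\|v\|_{2,2}\le\varepsilon_2$ and $a,b\ge0$, then
\[
\|Q(u)-Q(v)\|_{0,a+b}\le C\big(\|u\|_{2,2+a}+\|v\|_{2,2+a}\big)\|u-v\|_{2,2+b}.
\]
\end{lemma}
\begin{proof}
When lengths are divided by $\rho(z)$, the potential $u$ becomes $\rho(z)^{-2}u$, and the value of $Q$ is unchanged. By bounded geometry, the function defining the rescaled $Q$ has uniformly bounded derivatives. It vanishes to second order in $(du,\nabla du)$. Taylor's formula and the product rule for H\"older norms give
\[
|Q(u)-Q(v)|_{0;z}\le C\rho(z)^{-4}\big(|u|_{2;z}+|v|_{2;z}\big)|u-v|_{2;z}.
\]
Multiply by $\rho(z)^{-a-b}$ and take the supremum.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $f_0:L\to X$ be a Lagrangian conifold in a K\"ahler--Einstein manifold. For each $i$, let $\Sigma_{i,-}$ be a Lagrangian shrinker asymptotic to the cone $C_i$ at $x_i$. Let $\delta\in(0,1)$ satisfy \eqref{eq:mu}, and let $\varepsilon>0$. For all small $T>0$, there is a smooth Lagrangian mean curvature flow $\mathbf f_t:M_-\to X$, $t\in[-T/2,0)$, with the following properties.
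\begin{enumerate}
\item[(a)] Away from the points $x_i$, it converges smoothly as $t\uparrow0$ to $\mathbf f_0=\Phi_{f_0}\circ du_0$, where $r^{-1}|du_0|+|\nabla du_0|\le\varepsilon r^\delta$.
\item[(b)] For some constant $C$, its second fundamental form satisfies
\[
|A|^2\le\frac{C}{\operatorname{dist}(\mathbf f_t,\{x_1,\dots,x_m\})^2+|t|}.
\]
\item[(c)] The immersions $|t|^{-1/2}\,\Upsilon_i^{-1}\circ\mathbf f_t$ converge locally smoothly to $\Sigma_{i,-}$ as $t\uparrow0$, after reparametrization.
\item[(d)] If $f_0$ is injective and the shrinkers are embedded, then $\mathbf f_t$ is an embedding for $t<0$.
\end{enumerate}
Suppose that Lagrangian expanders $\Sigma_{i,+}$ asymptotic to the $C_i$ are also given. Then the flow can be chosen to continue as a smooth Lagrangian mean curvature flow of $M_+$ for $t\in(0,T/2]$. It is smooth across $t=0$ away from the $x_i$. Statements (b), (c) and (d) hold for positive times, with the expanders in place of the shrinkers.
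\end{theorem}
\begin{proof}
Consider the map
\[
u\mapsto\cG\big(-E+Q(u)\big)
\]
on the closed ball of radius $2\|\cG\|\,\|E\|_{0,\delta}$ in $C^2_{2+\delta}(\cM)$. By Lemma \ref{lem:error} and Proposition \ref{prop:inverse}, this radius tends to zero with $T$. Since $\rho\le2$, we have $\|u\|_{2,2}\le C\|u\|_{2,2+\delta}$. Lemma \ref{lem:Q} with $(a,b)=(0,\delta)$ shows that, for small $T$, the map preserves the ball and is a contraction. Its fixed point solves \eqref{eq:PDE}, and
\begin{equation}\label{eq:small}
\|u\|_{2,2+\delta}\to0\qquad\text{as }T\to0 .
\end{equation}

Equation \eqref{eq:PDE} has smooth coefficients on $\cM$ and is uniformly parabolic along $u$. Hence $u$ is smooth for $t>-T$. By Lemma \ref{lem:scalar}, the family $\Phi_{f_t}\circ du$ is a Lagrangian mean curvature flow up to reparametrization. This is $\mathbf f_t$.

Near the singular points, $E=E^{\rm in}$ has all its rescaled derivatives bounded by multiples of $\rho$. Differentiating \eqref{eq:PDE} and applying interior Schauder estimates at scale $\rho$ gives
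\begin{equation}\label{eq:higher}
|\partial_t^j\nabla^ku|\le C_{jk}\rho^{2+\delta-2j-k}
\end{equation}
where $\rho\le\sqrt T/2$. The rest of $\cM\cap\{|t|\le T/2\}$ has compact closure in $\cM$. So \eqref{eq:higher} holds there too, with constants depending on $T$.

Statement (a) follows from \eqref{eq:small}. The bounded geometry of $f_t$ and \eqref{eq:higher} give $|A|\le C/\rho$, which implies (b).

Fix $K>0$. For $|t|$ small, condition (ii) in the definition of a conifold shows that only the inner part of the flow meets the ball of radius $K\sqrt{|t|}$ about $x_i$. There $|t|^{-1/2}\Upsilon_i^{-1}\circ f_t$ is the soliton dilated by $(s(t)/t)^{1/2}\to1$. The rescaled potential $u/|t|$ is $O(|t|^{\delta/2})$ with all derivatives. This proves (c) on both sides of $t=0$.

Suppose that (d) fails for a sequence $T_j\to0$. Then there are distinct points $z_j,z_j'$ in one time slice with the same image. By \eqref{eq:small}, the time slices of $\mathbf f$ are injective on each $P(z)$. So $z_j'\notin P(z_j)$. After passing to a subsequence, there are two cases.

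If the common image stays away from the $x_i$, then $z_j$ and $z_j'$ converge to distinct points of $L'$ with the same image under $f_0$. This is impossible.

Otherwise the common image tends to some $x_i$. Then both points lie in the inner or conical part at $p_i$, and $\rho(z_j')/\rho(z_j)\to1$. Rescale by $\rho(z_j)^{-1}$. By \eqref{eq:small} and the bound $r^{-1}|\beta|+|\nabla\beta|\le CT/R^2$, the slices converge in $C^1$ near these points to a slice of the self-similar flow. The two points converge to distinct points of that slice, with the same image and with $|x|^2+|s|=1$. The slice is either a dilate of the soliton or the cone, and both are embedded. This contradiction proves (d).
\end{proof}

To deduce Theorem \ref{thm:A}, we need a conifold with a single, prescribed singular point.

\begin{lemma}\label{lem:cap}
Let $C$ be the asymptotic cone of a Lagrangian shrinker $\Sigma$. There is a Lagrangian conifold in $\C^n$ with exactly one singular point, which is mapped to the origin and near which the conifold coincides with $C$. It can be chosen injective if the link of $C$ is embedded.
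\end{lemma}
\begin{proof}
If $\Gamma$ is empty, take $L$ to be a point. Otherwise, let $\Sigma^0$ be the compact manifold obtained by truncating the ends of $\Sigma$ at a large radius. Its boundary is $\Gamma$. Put
\[
L'=\big((0,4]\times\Gamma\big)\cup_\Gamma\Sigma^0 .
\]
The differential of a Lagrangian immersion trivializes the complexified tangent bundle. Thus $dc$ and $dF_-$ trivialize $TL'\otimes\C$ on the two pieces.

Along $\Gamma$, write $TL'=\R\partial_r\oplus T\Gamma$. The vector $\partial_r$ points into $\Sigma^0$. By \eqref{eq:AC}, the two trivializations along $\Gamma$ are therefore homotopic to
\[
(a,v)\mapsto a\iota+d\iota(v)\qquad\text{and}\qquad(a,v)\mapsto-a\iota+d\iota(v).
\]
These are joined by the complex isomorphisms $(a,v)\mapsto e^{i\phi}a\iota+d\iota(v)$, $0\le\phi\le\pi$. Hence $dc$ extends from a neighborhood of $(0,2]\times\Gamma$ to a trivialization over $L'$. Theorem \ref{thm:GL} gives a Lagrangian immersion of $L'$ that equals $c$ on $(0,2]\times\Gamma$.

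Now replace this immersion by the graph of the differential of a small generic function vanishing on $(0,1]\times\Gamma$. Since $n<2n$, transversality allows us to assume that the result misses the origin. Adding the vertex gives a conifold.

If $\iota$ is an embedding, then $c$ is injective. By transversality, we may then also assume that the only self-intersections are finitely many transverse double points. We remove them by Theorem \ref{thm:surgery}, using small balls that do not contain the origin. A smaller neighborhood of the vertex is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a Darboux chart centered at $x_0$ whose differential at the origin is the given identification. Dilate the conifold of Lemma \ref{lem:cap} until it fits inside the chart. Its image is a Lagrangian conifold in $X$, so Theorem \ref{thm:main} applies. By (b), the flow is of Type I and is regular away from $x_0$. By (c), its tangent flow at $(x_0,0)$ is $\sqrt{-t}\,\Sigma$. This point is singular because $\Sigma$ is not flat. Embeddedness follows from (d).
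\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SW}]
Lee and Wang \cite[Proposition 2.1]{LW1} show that, up to a common dilation,
\begin{align*}
F_-(a,\phi)&=\big(\sqrt q\,\cosh a\;e^{ip\phi},\ i\sqrt p\,\sinh a\;e^{-iq\phi}\big),\\
F_+(a,\phi)&=\big(\sqrt q\,\sinh a\;e^{ip\phi},\ i\sqrt p\,\cosh a\;e^{-iq\phi}\big)
\end{align*}
are a Lagrangian shrinker and a Lagrangian expander on $\R\times S^1$. In the coordinate $\sqrt{|s|}\sinh a$, the families $\sqrt{|s|}\,F_\pm$ are smooth up to $s=0$ away from the origin. So \eqref{eq:AC} holds.

The end $a\to+\infty$ of $F_-$ is asymptotic to $C_{p,q}$. The other end is asymptotic to the image of $C_{p,q}$ under $(z_1,z_2)\mapsto(z_1,-z_2)$. If $p$ is even, then $F_-$ is invariant under the free involution $(a,\phi)\mapsto(-a,\phi+\pi)$. It descends to a M\"obius band whose only end is asymptotic to $C_{p,q}$. For $(p,q)=(2,1)$, this band and its link are embedded. Part (a) now follows from Theorem \ref{thm:A} and Theorem \ref{thm:main}(a).

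If $p$ and $q$ are odd, the shift $\phi\mapsto\phi+\pi$ shows that $F_-$ and $F_+$ have the same cone. The eternal solutions of \cite[\S3.3]{JLT} are swept out by the quadrics
\[
x_1^2+\dots+x_k^2-x_{k+1}^2-\dots-x_n^2=\text{const}\cdot s .
\]
These vary smoothly through $s=0$ away from the origin. Hence the shrinker and the expander satisfy \eqref{eq:AC} with a common cone. In both cases, apply the last part of Theorem \ref{thm:main} to the conifold used for Theorem \ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Use the conifold of Lemma \ref{lem:cap}. We are in the Euclidean case, so $\kappa=0$, $E^{\rm in}=0$, and $\cD=\cD_0$ on the inner region. Since $\lambda>1$, we can choose $\delta$ satisfying \eqref{eq:mu} with
\[
2\lambda-2<\delta<4\lambda-4 .
\]
Let $\epsilon=R^{1+\delta}$ and $u_1=\epsilon\chi_1\hat\varphi$, where $\chi_1=\chi(4\rr/R)$. By \eqref{eq:eig}, $\|u_1\|_{2,2\lambda}\le C\epsilon$. The function $\cD u_1=\epsilon[\cD,\chi_1]\hat\varphi$ is supported where $\rho$ is comparable to $R$. Hence
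\[
\|\cD u_1\|_{0,\delta}\le C\epsilon R^{2\lambda-2-\delta}\le CR .
\]
Lemma \ref{lem:Q} with $a=b=2\lambda-2$ gives $\|Q(u_1)\|_{0,\delta}\le C\epsilon^2$. As before, Lemma \ref{lem:Q} with $(a,b)=(0,\delta)$ shows that
\[
v\mapsto\cG\big(-E-\cD u_1+Q(u_1+v)\big)
\]
has a fixed point in $C^2_{2+\delta}(\cM_-)$ for small $T$, and that its norm tends to zero with $T$.

The function $u=u_1+v$ solves \eqref{eq:PDE} and is small in $C^2_{2\lambda}$. The proof of Theorem \ref{thm:main} therefore applies to it, with $2\lambda$ in place of $2+\delta$ in \eqref{eq:small} and \eqref{eq:higher}. On compact subsets of $\Sigma$, the rescaled potential is
\[
e^\tau u=\epsilon\,e^{-(\lambda-1)\tau}\varphi+O(e^{-\delta\tau/2})\qquad\text{in }C^2,
\]
and $\delta/2>\lambda-1$. A parabolic dilation of the flow by a factor $\ell$ replaces $\epsilon$ by $\epsilon\ell^{2-2\lambda}$. Choose $\ell$ so that this equals $1$. Finally, the graph of a small closed form $\beta$ is the normal graph of $-J\beta^\sharp$ up to quadratic terms. This gives the stated expansion.
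\end{proof}

\appendix
\section{Results quoted in the proofs}

\begin{theorem}[Schauder estimates {\cite[Chapter IV, \S10]{LSU}}]\label{thm:Schauder}
Let $u$ solve $\partial_tu-a^{ij}\partial_{ij}u-b^i\partial_iu=h$ on $B_2\times[t_0,t_1]$, where $t_1-t_0\le8$. Assume that the operator is uniformly parabolic, and that its coefficients and their first derivatives are bounded. Then, in parabolic H\"older norms,
\[
\|u\|_{C^{2,1/2}(B_1\times[t_0,t_1])}\le C\big(\|u\|_{C^0}+\|h\|_{C^{0,1/2}}+\|u(\cdot,t_0)\|_{C^{2,1/2}(B_2)}\big).
\]
The constant depends only on $n$ and the bounds on the coefficients, and not on $t_1-t_0$. The last term may be omitted if the left side is restricted to $t\ge t_0+1$.
\end{theorem}

The next statement is the relative $h$-principle for Legendrian immersions into $\C^n\times\R$, followed by projection to $\C^n$.

\begin{theorem}[Gromov--Lees {\cite{Gro,Lee}, \cite[\S16.1]{EM}}]\label{thm:GL}
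Let $N$ be an $n$-manifold and $K\subset N$ a closed subset. Let $j$ be a Lagrangian immersion of a neighborhood of $K$ into $\C^n$ with $j^*\nu_0=0$. Suppose that, near $K$, the complexification of $dj$ agrees with a complex bundle isomorphism $TN\otimes\C\to N\times\C^n$. Then there is a Lagrangian immersion $N\to\C^n$ that equals $j$ near $K$.
\end{theorem}

\begin{theorem}[Lagrangian surgery \cite{Pol}]\label{thm:surgery}
A transverse double point of a Lagrangian immersion can be removed inside an arbitrarily small ball. The two sheets are replaced by an embedded Lagrangian handle $S^{n-1}\times[0,1]$, and the immersion is unchanged outside the ball.
\end{theorem}

\end{document}
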